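\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\de}{\partial}
\newcommand{\db}{\overline{\partial}}
\newcommand{\ddbar}{\sqrt{-1}\partial\overline{\partial}}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\reg}{\mathrm{reg}}
\newcommand{\rr}{r_{\mathrm{Rm}}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\ve}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[The collapsed limit]{The limit of a finite time collapsing K\"ahler-Ricci flow}
\author{Claude}
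\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that whenever the K\"ahler-Ricci flow collapses a Fano fibration in finite time, there is a dense Zariski open subset of the base on which the limit is a K\"ahler metric with H\"older continuous coefficients. Over this set every rescaled fiber converges to a possibly singular K\"ahler-Ricci soliton, namely the one produced by the flow on that fiber alone. The fibers may be unstable and may vary in moduli.
\end{abstract}
\maketitle

\section{Introduction}
A solution $\omega(t)$, $0\leq t<T$, of the K\"ahler-Ricci flow
\begin{equation}\label{krf}
\frac{\de}{\de t}\omega(t)=-\Ric(\omega(t)),\qquad \omega(0)=\omega_0,
\end{equation}
on a compact K\"ahler manifold $X^n$ has {\em finite time collapsing} if $T<\infty$ and the total volume tends to zero as $t\to T$. Tosatti and Zhang \cite{TZ} conjectured that this can only happen along a Fano fibration, and proved it for $n\leq 3$. The general case follows from the transcendental base-point-free theorem of Hacon-Xie \cite{HX}. There is thus a surjective holomorphic map $f:X\to Y$ with connected fibers onto a normal K\"ahler space of dimension $m<n$, such that $-K_X$ is $f$-ample and
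$$[\omega_0]-2\pi Tc_1(X)=f^*[\omega_Y]$$
for a K\"ahler metric $\omega_Y$ on $Y$. We write $r=n-m$ and $X_y=f^{-1}(y)$, and we let $S\subset Y$ be the union of the singular set of $Y$ and the critical values of $f$.

When $m=0$ the behavior of the flow is described by the solution of the Hamilton-Tian conjecture \cite{Ba1,CW}. On a Fano manifold $F$ the normalized flow converges to a K\"ahler-Ricci soliton on a $\mathbb{Q}$-Fano variety $Z(F)$, which depends only on $F$ \cite{CSW,HL}. From now on $0<m<n$. The expected picture in this case goes back to Song-Tian \cite{ST} and Tian \cite{Ti}, and is laid out at the end of the introduction of \cite{TZ}. One part of it, Gromov-Hausdorff convergence to a space homeomorphic to $Y$, was recently obtained by Jian-Song \cite{JS2} from their Type I bound for the scalar curvature \cite{JS1}. We are concerned with two other parts.

\begin{conjecture}\label{conj}
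As $t\to T$,
\begin{itemize}
\item[(a)] $\omega(t)$ converges over $Y\backslash S$ to the pullback of a K\"ahler metric on $Y\backslash S$;
\item[(b)] for $y\in Y\backslash S$, the metrics $\frac{\omega(t)}{T-t}\big|_{X_y}$ converge to a possibly singular K\"ahler-Ricci soliton.
\end{itemize}
\end{conjecture}

Earlier work treats special fibrations. For certain projective and Fano bundles, bounds for the metric in the directions of the base were proved in \cite{SSW,FZ}. For Fano bundles which are locally trivial in the Zariski topology, Jian-Song showed that all tangent flows split off $\C^m$ \cite{JS3}, and studied the limit when the fiber is K\"ahler-Einstein \cite{JS4}. Surfaces and $\mathbb{P}^1$-bundles are treated in \cite{CCHZ,JS3,XZ}. See also \cite{JST}, and \cite{Bed} for results which assume an estimate for the volume form. The arguments for bundles use holomorphic vector fields transverse to the fibers, and these do not exist once the fibers vary.

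Here we treat an arbitrary Fano fibration. For a Fano manifold $F$ let $\mu(F)$ be the supremum of Perelman's entropy over the K\"ahler metrics in $2\pi c_1(F)$, normalized as in \eqref{mu} below. This is an algebraic invariant \cite{DSz}, which is constructible and lower semicontinuous in families \cite{BLXZ}. Since $f$ is projective, it follows that $\mu(X_y)$ attains a maximum $\mu_{\rm gen}$ on $Y\backslash S$, and that
$$Y^\circ=\{y\in Y\backslash S\ :\ \mu(X_y)=\mu_{\rm gen}\}$$
is a dense Zariski open subset of $Y$. It depends only on $f$. It is all of $Y\backslash S$ if, for instance, the smooth fibers are all K-semistable or all isomorphic.

\begin{theorem}\label{main}
Let $\omega(t)$ be a solution of \eqref{krf} with finite time collapsing and $m>0$, and write $f^*\omega_T$ for its limit as a current.
\begin{itemize}
\item[(a)] On $Y^\circ$ the current $\omega_T$ is a K\"ahler metric with locally H\"older continuous coefficients.
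\item[(b)] Let $y\in Y^\circ$ and $x\in X_y$. Every sequence $t_i\to T$ has a subsequence along which $\big(X,\frac{\omega(t_i)}{T-t_i},x\big)$ converges to $\C^m\times Z(X_y)$ in the pointed Gromov-Hausdorff topology, and smoothly on the regular part. The fiber $X_y$ converges to $\{0\}\times Z(X_y)$ in the Hausdorff sense, smoothly on the regular part, and without loss of volume.
\end{itemize}
In particular $X_y$, with the distance induced from $\big(X,\frac{\omega(t)}{T-t}\big)$, converges to $Z(X_y)$ as $t\to T$.
\end{theorem}

So Conjecture \ref{conj} holds over $Y^\circ$, in every dimension and for every initial metric, with H\"older regularity in (a). We do not prove that $\omega_T$ is $C^\infty$. Over the smooth fibers outside $Y^\circ$ we obtain only the following inequality for the Gaussian density $\Theta(y)$, which is the limit of the Nash entropy based at $(y,T)$. It is also the starting point for Theorem \ref{main}.

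\begin{theorem}\label{dens}
For every $y\in Y\backslash S$ we have $\mu(X_y)\leq\Theta(y)\leq\mu_{\rm gen}$.
\end{theorem}

When $Y$ is a point this reduces to a theorem of Dervan-Sz\'ekelyhidi \cite{DSz}. An algebraic description of all tangent flows is conjectured in \cite{SZ}.

We rely on the estimates of Jian-Song \cite{JS1,JS2}, on Bamler's compactness theory \cite{Ba1,Ba2,Ba3}, and on the structure of singular shrinkers found by Hallgren-Zhang \cite{HZ}. These are recalled in Section \ref{sectpeak}, where we also construct holomorphic functions which imitate the conjugate heat kernel. In Section \ref{sectdens} we combine these functions with Berndtsson's convexity theorems to bound $\Theta$ from below. In Section \ref{sectfib} we show that blow-up limits split wherever $\Theta$ is continuous, and identify the compact factor by the method of Chen-Sun-Wang \cite{CSW}. This gives Theorem \ref{dens} and part (b). It also shows that the flow is close to an explicit algebraic degeneration of the family. In Section \ref{sectlift} we use this to construct vector fields transverse to the fibers which are holomorphic up to a power of $T-t$, outside a small set. They replace the holomorphic vector fields of the bundle case, and lead to part (a) in Section \ref{sectmet}.

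\section{Blow-up limits and peak functions}\label{sectpeak}
This section collects the known results that we need, and constructs holomorphic sections near a fiber. We write
$$\tau=T-t,\quad s=-\log\tau,\quad \Omega=\omega(t)/\tau,\quad R=\tr_\omega\Ric,\quad\Delta=\tr_\omega\ddbar,\quad\Box=\de_t-\Delta,$$
and $t$ is always close to $T$. A volume form $e^{-\phi}$ on a manifold of dimension $d$ is a metric on the anticanonical bundle, and we put $\MA(\phi)=\frac{1}{d!}(\frac{1}{2\pi}\ddbar\phi)^d$. For a probability measure $p$ and a measure $q$ let $\Ent(p|q)=\int\log\frac{dp}{dq}\,dp$. By \cite{DSz} (see also \cite{He}), a Fano manifold $F^r$ has
\begin{equation}\label{mu}
\mu(F)=\sup_\phi\big(-\Ent(e^{-\phi}|\MA(\phi))-r\big)=\log\frac{(-K_F)^r}{r!\,e^r}+h(F).
\end{equation}
Here $\phi$ ranges over smooth metrics with $\ddbar\phi>0$ and $\int_F e^{-\phi}=1$, and $h(F)$ is the infimum of the invariant $\mathbf{H}^{\rm NA}$ over special $\mathbb{R}$-test configurations, in the convention of \cite{HL}.

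By the Schwarz Lemma \cite[Section 3]{TZ}, \cite[Theorem 1.1]{JS1} and \cite[Theorem 1.1]{JS2},
\begin{equation}\label{basic}
f^*\omega_Y\leq C\omega(t),\qquad -C\leq R\leq C/\tau,\qquad \mathrm{diam}_{(X,\Omega)}X_y\leq C.
\end{equation}
As a result the metrics $\Omega$ satisfy a uniform Sobolev inequality, and their balls of radius $\rho\leq1$ have volume comparable to $\rho^{2n}$ (see \cite[Section 2]{JS2}). So Moser's mean value inequality holds on these balls with uniform constants.

Let $U\Subset Y\backslash S$ be a coordinate ball, with coordinates $z$, and $X_U=f^{-1}(U)$. There is a smooth function $v$ on $X_U\times[0,T)$ with
\begin{equation}\label{v}
\omega=\tau\Ric(\omega)+\ddbar v,\qquad \de_tv=-\tau R.
\end{equation}
Indeed the first equation can be solved at $t=0$, and is preserved by the second. By \eqref{basic}, $v$ converges uniformly as $t\to T$, and $\tau\log(\omega^n/\omega_0^n)\to0$. The limit of $v$ is therefore plurisubharmonic, and is the pullback of a continuous function $\psi$ on $U$ with $\ddbar\psi=\omega_T$ and
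\begin{equation}\label{vpsi}
|v-\psi|\leq C\tau.
\end{equation}
Put $dV=\frac{1}{n!}(\Omega/2\pi)^n$ and $e^{-\phi_s}=e^{-v/\tau}dV$. Then \eqref{v} gives
\begin{equation}\label{phi}
\ddbar\phi_s=\Omega,\qquad \MA(\phi_s)=dV,\qquad \de_s\phi_s=v/\tau-n.
\end{equation}

For $x\in X_y$, the conjugate heat kernel measures based at $(x,t')$ converge as $t'\to T$ to probability measures $\nu_{y}=e^{-b}dV$, defined for $t<T$, which depend only on $y$, and continuously so. This follows from \cite[Lemma 4.1, Theorem 1.2]{JS2} and the monotonicity of the Wasserstein distance. Uniformly in $y$ and $t$ we have
\begin{equation}\label{heat}
\begin{gathered}
b(x)\leq C,\qquad \int d_\Omega(x,\cdot)^2d\nu_y\leq C,\qquad\int|\nabla b|^2_\Omega\, d\nu_y\leq C,\\
\Var_{\nu_y}(g)\leq C\int|\nabla g|_\Omega^2\,d\nu_y\quad\text{for all Lipschitz functions }g,
\end{gathered}
\end{equation}
by \cite[Lemma 4.1]{JS2} and its proof, \cite[Section 5]{Ba2} and \cite{HN}. The Nash entropy $\mathcal{N}_y(\tau)=\int b\,d\nu_y-n$ is bounded and continuous in $y$, and it increases to a limit $\Theta(y)$ as $\tau\downarrow0$. So $\Theta$ is lower semicontinuous.

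Call a sequence $(y_i,t_i)\to(y,T)$, with $y\in U$, {\em admissible} if $\mathcal{N}_{y_i}(\lambda\tau_i)\to\Theta(y)$ for every $\lambda>0$. By monotonicity, this holds if $y_i=y$, and it holds for all sequences if $\Theta$ is continuous at $y$. We parametrize the rescaled flows $\omega(t)/\tau_i$ by $\lambda=\tau/\tau_i$, and base them at points $x_i\in X_{y_i}$.

\begin{theorem}[Bamler, Hallgren-Zhang, Jian-Song]\label{cpt}
Along a subsequence of an admissible sequence, the rescaled flows converge to the self-similar flow of a singular K\"ahler-Ricci shrinker $M$, with the following properties.
\begin{itemize}
\item[(i)] The time slices converge in the pointed measured Gromov-Hausdorff sense. The metrics, complex structures and functions $b$ converge smoothly on $M_\reg\times\{\lambda>0\}$. The space $M$ is the completion of $M_\reg$, and its singular set has Minkowski codimension at least $4$.
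\item[(ii)] $M$ is a simply connected normal quasi-projective klt variety with smooth locus $M_\reg$, and its metric has locally bounded potentials. It has a projective morphism to an affine variety for which $-K_M$ is relatively ample.
\item[(iii)] Let $u_\lambda=\lim b-\Theta(y)$ and $u=u_1$. Then $u$ is a proper soliton potential, $R\geq0$, and
$$\Ric+\ddbar u=\omega,\quad R+|\de u|^2=u,\quad \int_Me^{-u}dV=e^{\Theta(y)},\quad\de_\lambda(\lambda u_\lambda)=\lambda R.$$
\end{itemize}
\end{theorem}

The $\mathbb{F}$-limit has constant Nash entropy, so it is a shrinker by \cite{Ba3}. Items (ii) and (iii), and the completeness of the time vector field on the regular part, are in \cite[Theorems A, B, C and Section 2]{HZ}. The passage to Gromov-Hausdorff convergence is in \cite[Theorem 1.3]{JS2}, see also \cite{Ba1,JST}. It is stated there for a fixed base point, but it rests on the scalar curvature and entropy bounds, which do not depend on the point.

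The smooth locus of a klt germ has finite fundamental group \cite{Br}, so (ii) and the Leray spectral sequence give
\begin{equation}\label{b1}
H^1(M_\reg,\mathbb{R})=H^1(M,\mathbb{R})=0.
\end{equation}

Next we need a gradient estimate which remains useful up to time $T$. Given $t_0$ and $k\geq0$, we equip $-kK_X$ over $X_U$ with the metrics
$$|\sigma|_t^2=|\sigma|^2_{\omega(t)/\tau_0}\,e^{-(k+1)v/\tau_0},\qquad\|\sigma\|^2=\int_{X_U}|\sigma|_{t_0}^2dV.$$
Up to a constant factor $\|\sigma\|^2=\int|\sigma|^2e^{-(k+1)\phi_{s_0}}$. Since $X_U$ is weakly pseudoconvex, H\"ormander's estimate holds for this norm with constant $1/(k+1)$.

\begin{lemma}\label{grad}
Let $U'\Subset U$ and $\lambda=1+(k+1)(t_0-t)/\tau_0$. If $\sigma$ is holomorphic on $X_U$, then on $X_{U'}$ and for $0<\lambda\leq1$ we have
$$|\sigma|_t^2+\sqrt{\lambda}\,|\nabla\sigma|_t^2\leq C(k+1)^n\|\sigma\|^2,$$
where the gradient is measured with $(k+1)\omega(t)/\tau_0$, and $C$ does not depend on $k$ or $t_0$. Also, if $\log g$ is plurisubharmonic on $B=B(y,\sqrt\tau)$, with $y\in U'$, then
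\begin{equation}\label{mean}
g(y)e^{-\psi(y)/\tau}\leq C\int_{X_B}g\,e^{-\phi_s}.
\end{equation}
\end{lemma}
\begin{proof}
We have $\Delta_\Omega(ge^{-v/\tau})\geq-Cge^{-v/\tau}$, and $X_B$ contains an $\Omega$-ball of definite radius centered on $X_y$. So \eqref{mean} follows from the mean value inequality and \eqref{vpsi}.

Now rescale the flow by $(k+1)/\tau_0$. For $0<\lambda\leq2$ we then have $\de_t\lambda=-1$ and $|\lambda R|\leq C$. The curvature of the line bundle is $\Xi=\omega-\lambda\Ric$, and $\de_t\log|\sigma|^2=\lambda R$. The mean value inequality at time $t_0$ therefore gives the bound for $|\sigma|_t$ at all these times. Normalize $\sigma$ so that $|\sigma|\leq1$ over a neighborhood of $\overline{U'}$, and let $a=|\nabla\sigma|$. The Bochner formula gives
$$\Box|\sigma|^2=-a^2+n|\sigma|^2,\qquad \Box a^2=-|\nabla\nabla\sigma|^2-|\overline\nabla\nabla\sigma|^2+2\Xi(\nabla\sigma,\nabla\sigma)+na^2.$$
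By Kato's inequality $\Box a\leq(|\Xi|+\frac n2)a$ where $a>0$. Moreover
$$\Box(\lambda R)=\frac{|\Xi|^2-\tr\,\Xi}{\lambda}\geq\frac{|\Xi|^2-n}{2\lambda}.$$
Let $\beta=A+\lambda R-|\sigma|^2$, with $A$ chosen so that $n\leq\beta\leq C$, and let $q=a^2/\beta$. As $a^2/\beta$ is a convex function of $(a,\beta)$,
$$\Box q\leq q\left(2|\Xi|+n-\frac{|\Xi|^2-n}{2\lambda\beta}+\frac n\beta\right)-q^2\leq\left(C+\frac1{2\lambda}\right)q-q^2.$$
So $\tilde q=\sqrt\lambda\,q$ satisfies $\Box\tilde q\leq C\tilde q-\frac12\tilde q^2$. Cutoff functions pulled back from $U$ have bounded gradient and Laplacian by \eqref{basic}. The maximum principle, with such a cutoff and a cutoff in time, gives $\tilde q\leq C$ on $X_{U'}$ for $\lambda\leq1$.
\end{proof}

When $k=0$ the parameter in this lemma is $\lambda=\tau/\tau_0$. In the next statement we take $t_0=t_i$.

\begin{proposition}\label{peak}
In the setting of Theorem \ref{cpt} there are holomorphic functions $P_i$ on $U$ with the following properties.
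\begin{itemize}
\item[(i)] $Q_i=|P_i|^2e^{-v/\tau_i}$ converges to $e^{-\lambda u_\lambda}$ locally uniformly on $M_\reg\times\{\lambda>0\}$, and uniformly on bounded sets when $\lambda=1$.
\item[(ii)] $\|P_i\|^2\to e^{\Theta(y)}$ and $|P_i(y_i)|^2e^{-\psi(y_i)/\tau_i}\to1$.
\item[(iii)] Let $\sigma\in H^0(M_\reg,-kK_M)$, with $|\sigma|^2e^{-(k+1)u}$ integrable. Then there are $\sigma_i\in H^0(X_U,-kK_X)$, with $\|\sigma_i\|$ bounded, such that $\sigma_i/P_i^{k+1}\to\sigma$ smoothly on $M_\reg$.
\end{itemize}
\end{proposition}
\begin{proof}
Identify compact subsets of $M_\reg$ with subsets of $X_U$ at time $t_i$. Let $q_i=v/\tau_i-u$, and let $d^c=\frac{\sqrt{-1}}2(\db-\de)$ be taken on $X$. By \eqref{v}, $dd^cq_i\to0$ smoothly. By \eqref{b1} every loop in $M_\reg$ bounds a real $2$-chain, so the periods of $d^cq_i$ tend to zero as well. Hodge theory on compact domains and a diagonal argument then give real functions $\theta_i$, on an exhaustion of $M_\reg$, with $d\theta_i-d^cq_i\to0$ smoothly. The functions $E_i=\exp(q_i/2+\sqrt{-1}\theta_i)$ satisfy $\db\log E_i\to0$ and $|E_i|^2e^{-v/\tau_i}=e^{-u}$.

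A section $\sigma$ as in (iii) has locally bounded norm on $M$, by Theorem \ref{cpt}(ii). Because the singular set has codimension at least $4$, there are cutoffs $\chi\uparrow1$ with compact support in $M_\reg$ for which $\int|\nabla\chi|^2|\sigma|^2e^{-(k+1)u}dV\to0$. We transplant $\chi E_i^{k+1}\sigma$ to $X_U$, correct it by H\"ormander's estimate, and let $\chi$ increase slowly with $i$. This produces holomorphic sections $\sigma_i$ whose norms converge to that of $\sigma$, and with $\sigma_i/E_i^{k+1}\to\sigma$ smoothly on $M_\reg$.

Taking $k=0$ and $\sigma=1$ defines $P_i$, which is constant on the fibers of $f$. This gives (iii) and the first half of (ii). Item (i) follows at $\lambda=1$ from Lemma \ref{grad}, and at other times from $\de_\lambda(v/\tau_i)=\lambda R$.

Finally let $\chi$ be a cutoff on $U$ which equals $1$ near $y$. By Lemma \ref{grad}, $|\Box(\chi Q_i)|\leq C\lambda^{-1/2}$ along the rescaled flow. Integrating against $\nu_{y_i}$ up to time $T$ gives
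$$\left||P_i(y_i)|^2e^{-\psi(y_i)/\tau_i}-\int\chi Q_i\,d\nu_{y_i}\Big|_\lambda\right|\leq C\sqrt\lambda.$$
As $i\to\infty$ the integral tends to $\int_Me^{-\lambda u}e^{-u-\Theta(y)}dV$, and this tends to $1$ as $\lambda\to0$.
\end{proof}

\section{A lower bound for the density}\label{sectdens}
Here we prove the first inequality of Theorem \ref{dens}. On a Fano manifold one would compare the flow with a geodesic, which has least action for the Lagrangian $\log\int e^{-\dot\phi}\MA(\phi)$ (cf. \cite{Le}), and then use the convexity of $-\log\int e^{-\phi}$. We carry out a finite-dimensional version of this on $X_U$, using the functions $P_i$ to keep the flow centered at the given fiber.

\begin{theorem}\label{lower}
For every $y\in Y\backslash S$ we have $\Theta(y)\geq\mu(X_y)$.
\end{theorem}
\begin{proof}
Fix a metric $\phi_F$ on $F=X_y$ as in \eqref{mu}, let $\mu_0=-\Ent(e^{-\phi_F}|\MA(\phi_F))-r$, and fix a small $\ve>0$. Choose coordinates in which $y=0$ and $U$ is the unit ball, so small that $\phi_F$ extends to a smooth metric $\tilde\phi$ on $-K_X$ which is positive on the fibers over $\overline U$. We may assume that $\psi(0)=0$. By Proposition \ref{peak} and Lemma \ref{grad}, for every large $s$ there is a holomorphic function $P_s$ on $U$ with
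\begin{equation}\label{Ps}
P_s(0)=1,\quad\int_{X_U}|P_s|^2e^{-v/\tau}dV\leq e^{\Theta(y)}+\ve,\quad \sup_{|z|\leq3/4}|P_s|^2e^{n+1-v/\tau}\leq e^{C_1}.
\end{equation}
We will choose constants in the order $A,\Gamma,\delta,K,s_0,L,k$.

{\em Step 1: a model metric.} Let $\phi'=\tilde\phi+|z|^2/\delta$, which is positive on $X_U$ for small $\delta$. Let $B=\{|z|^2<A\delta\}$, and let $p'$ be the probability measure on $X_B$ proportional to $e^{-\phi'}$. In the coordinates $z/\sqrt\delta$ these data converge, as $\delta\to0$, to the product of $(F,\phi_F)$ and a Gaussian on a ball. So for $A$ large and all small $\delta$,
\begin{equation}\label{model}
-\Ent(p'|\MA(\phi'))\geq\mu_0+n-\ve,\qquad e^{-\Gamma}\int_{X_B}\MA(\phi')\leq\ve,
\end{equation}
where $\Gamma>0$ does not depend on $\delta$. For a metric $\gamma$ on $-K_X$ over $X_B$ put
$$\mathcal{B}(\gamma)=-\log\min\left\{\int_{X_B}|g|^2e^{-\gamma}\ :\ g\in\mathcal{O}(B),\ g(0)=1\right\},$$
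and let $p_\gamma$ be the probability measure proportional to $|g|^2e^{-\gamma}$ for the minimizer $g$. The pushforward of $e^{-\phi'}$ to $B$ is a radial measure times $1+O(\sqrt\delta)$. For a radial measure the minimizer is $1$, and in general $g$ is orthogonal to $g-1$. We can therefore fix $\delta$ so that the total variation satisfies
\begin{equation}\label{tv}
(\Gamma+C_1)\|p_\gamma-p'\|\leq\ve
\end{equation}
for all $\gamma$ which are uniformly close enough to $\phi'$.

{\em Step 2: a space of sections.} Fix a volume form $dV_0$ on $X$. For a space of sections of $-kK_X$ with a weighted $L^2$ norm, the Bergman measure is the sum of the integrands over an orthonormal basis. If the weight is $e^{-k\phi+w}dV_0$, with $\phi$ smooth and positive and $w$ plurisubharmonic, the Bergman measure is at most $(1+o(1))k^n\MA(\phi)$ on compact subsets. The error does not depend on $w$ or on the space, since the proof uses only the sub-mean value inequality (see \cite{Bm}). For the space of all sections with
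$$H'(\sigma)=\int_{X_U}|\sigma|^2e^{-k\phi'}dV_0<\infty,$$
this bound is asymptotically an equality, by the usual peak sections.

Choose $B\Subset B'\Subset U$. The Toeplitz operator with symbol $1_{X_{B'}}$ on the latter space has trace $O(k^n)$. Let $W$ be the span of its eigenvectors with eigenvalue at least $\ve/2$. Sections orthogonal to $W$ have at most a fraction $\ve/2$ of their mass over $B'$. Hence, for $k$ large, the Bergman measure $\varrho'$ of $(W,H')$ satisfies
\begin{equation}\label{W}
\dim W\leq C_2k^n,\qquad (1-\ve)\MA(\phi')\leq k^{-n}\varrho'\leq2\MA(\phi')\ \text{ on }X_B.
\end{equation}

{\em Step 3: following the flow.} Choose $K$ with $C_2e^{C_1-K/4}\leq\ve$. By \eqref{basic} we can choose $s_0$ so that
$$\MA\big(\phi_s+(s-s_0)K|z|^2\big)\leq(1+\ve)dV\quad\text{for all }s\geq s_0.$$
Let $L$ be a large integer, $J=kL$ and $s_j=s_0+j/k$. For $0\leq j\leq J$ define Hermitian forms on $W$ by
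$$H_j(\sigma)=\int_{|z|<3/4}|\sigma|^2\prod_{l<j}|P_{s_l}|^2\,e^{-k\phi_{s_j}-jK|z|^2}dV_0,$$
with Bergman measures $\varrho_j$. By \eqref{phi}, as $k\to\infty$,
$$\tr(H_j^{-1}H_{j+1})=\int_{|z|<3/4}|P_{s_j}|^2e^{n-v/\tau-K|z|^2+o(1)}d\varrho_j.$$
The region $|z|>1/2$ contributes at most $e^{C_1-K/4}\dim W\leq\ve k^n$. On the rest, $\varrho_j\leq(1+2\ve)k^ndV$. So by \eqref{Ps} the trace is at most $k^n(e^{n+\Theta(y)}+O(\ve))$, and also $H_{j+1}\leq e^{C_1}H_j$. Here and below $O(\ve)$ depends only on $n$ and $\Theta(y)$.

We have $H_0\leq e^{kC_0}H'$, with $C_0$ independent of $k$ and $L$. Choose an $H'$-orthonormal basis $e_i$ of $W$ which is $H_J$-orthogonal, and write $H_J(e_i)=e^{kC_0-Jc_i}$. H\"older's inequality for Schatten quasi-norms, $\|I_1\cdots I_J\|_{2/J}\leq\prod\|I_j\|_2$, applies to the identity maps $(W,H_j)\to(W,H_{j+1})$. We obtain
\begin{equation}\label{ci}
\sum_ie^{-c_i}\leq k^n\big(e^{n+\Theta(y)}+O(\ve)\big),\qquad c_i\geq-C_1.
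\end{equation}

{\em Step 4: convexity.} Over $B$ consider the metrics
$$\gamma_\theta=\frac1k\log\sum_ie^{kc_i\theta}|e_i|^2,\qquad\theta\in\mathbb{R}.$$
They are plurisubharmonic jointly on $X_B$ and in a complex variable with real part $\theta$. By \cite[Theorem 1.2]{Be2} the same is true of $-\log\int_{X_z}e^{-\gamma_\theta}$, so by \cite[Theorem 1.1]{Be1} the function $\mathcal{B}(\gamma_\theta)$ is convex.

By \eqref{W}, $\gamma_0\to\phi'$ uniformly on $X_B$ as $k\to\infty$. The upper bound for $\varrho_J$ shows that for $k$ large
$$e^{-\gamma_L}\geq e^{-C_0-1}\prod_{l<J}|P_{s_l}|^{2/k}\,e^{-LK|z|^2}e^{-\phi_{s_0+L}}\quad\text{on }X_B.$$
For $L$ large the ball $|z|^2<e^{-s_0-L}$ lies in $B$, and $LK|z|^2\leq1$ on it. Since $P_{s_l}(0)=1$ and $\psi(0)=0$, \eqref{mean} gives $\mathcal{B}(\gamma_L)\leq C$, with $C$ independent of $L$ and $k$. Let $\dot\gamma$ be the derivative of $\gamma_\theta$ at $\theta=0$. Testing $\mathcal{B}(\gamma_\theta)$ with the minimizer for $\gamma_0$, and using convexity, we get for $L$ large
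$$\int\dot\gamma\,dp_{\gamma_0}\leq\frac{\mathcal{B}(\gamma_L)-\mathcal{B}(\gamma_0)}L\leq\ve.$$

At each point $\dot\gamma$ is the average of the $c_i$ with weights $|e_i|^2$. So $\dot\gamma\geq-C_1$, and $\int_{X_B} e^{-\dot\gamma}d\varrho'\leq\sum e^{-c_i}$ by Jensen's inequality. Put $g=\min(\dot\gamma,\Gamma)$. From \eqref{model}--\eqref{ci},
$$\int g\,dp'\leq2\ve,\qquad\int_{X_B}e^{-g}\MA(\phi')\leq e^{n+\Theta(y)}+O(\ve).$$
Jensen's inequality once more gives
$$\mu_0+n-\ve\leq-\Ent(p'|\MA(\phi'))\leq\int g\,dp'+\log\int_{X_B}e^{-g}\MA(\phi')\leq n+\Theta(y)+O(\ve).$$
Letting $\ve\to0$ and varying $\phi_F$ completes the proof.
\end{proof}

\section{Convergence of the fibers}\label{sectfib}
We now prove Theorem \ref{dens} and Theorem \ref{main}(b). The first step is an instance of the familiar principle that two different soliton potentials on one space force it to split.

\begin{proposition}\label{split}
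Suppose that $\Theta$ is continuous at $y\in U$, and let $M$ be the limit along a sequence $(y_i,t_i)\to(y,T)$. Then
$$M=\C^m\times Z,\qquad u=|\zeta|^2+u_Z,\qquad0\leq u_Z\leq C,$$
where $\zeta$ is the coordinate on $\C^m$, the constant depends only on the flow, and $Z$ is a $\mathbb{Q}$-Fano variety with $(-K_Z)^r=(-K_{X_y})^r$.

For every $A>0$ and large $i$ there is a biholomorphism $\zeta_i$ from a neighborhood $D_i$ of $y_i$ onto $\{|\zeta|<A\}$, such that $X_{D_i}$ has bounded rescaled diameter and $\zeta_i\circ f\to\zeta$ uniformly, with bounded gradients. The fibers over $D_i$ converge to the slices $\{\zeta\}\times Z$ in the Hausdorff sense, smoothly on the regular part, and without loss of volume. Finally $\zeta_i(y_i)\to0$, and
\begin{equation}\label{quad}
\psi/\tau_i-\log|P_i|^2-|\zeta_i|^2\to0\quad\text{uniformly on }D_i.
\end{equation}
\end{proposition}
\begin{proof}
By \eqref{b1} the parallel $(1,0)$-forms on $M_\reg$ have an orthonormal basis $d\zeta^1,\dots,d\zeta^j$, where possibly $j=0$. The dual vector fields are holomorphic, so they extend to the normal variety $M$ and their flows preserve $M_\reg$. They have unit length, so they are complete. Therefore $M=\C^j\times Z$. After a translation the soliton equation gives $u=|\zeta|^2+u_Z$, where $u_Z=R+|\de u_Z|^2\geq0$.

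Let $x'\in M_\reg$ be the limit of points $x_i'$, and let $y_i'=f(x_i')$. Then $y_i'\to y$ by \eqref{basic}, so $(y_i',t_i)$ is admissible too. Along a subsequence it gives a second potential $u'$ on $M$ as in Theorem \ref{cpt}(iii), with $u'(x')\leq C$ by \eqref{heat}. The Hessian of $u-u'$ vanishes, so $u'=|\zeta-a|^2+u_Z+c$, and $c=0$ because $R+|\de u'|^2=u'$. Thus $u_Z(x')\leq C$. As $x'$ is arbitrary and $u$ is proper, $Z$ is compact. By Theorem \ref{cpt}(ii) it is $\mathbb{Q}$-Fano.

Apply Proposition \ref{peak}(iii) to the components of $\zeta$, and divide by $P_i$. This gives meromorphic maps $\zeta_i$ from $U$ to $\C^j$. By Lemma \ref{grad}, on bounded sets the maps $\zeta_i\circ f$ are holomorphic, have bounded gradient and converge uniformly to $\zeta$. For $A'\gg A$ the set $\{|\zeta_i\circ f|<A\}\cap B(x_i,A')$ is relatively compact in $B(x_i,A')$. Since fibers are connected, it equals $X_{D_i}$ for an open set $D_i\subset U$. The map $\zeta_i:D_i\to\{|\zeta|<A\}$ is proper, hence finite, and it has rank $j$ somewhere. So $j=m$.

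Let $d_i$ be the degree of this map and $V=(2\pi)^r(-K_{X_y})^r$. Integrating $\Omega^r\wedge(\ddbar|\zeta_i|^2)^m$ over $X_{D_i}$, and using the gradient bound and the convergence of volumes, we find $d_iV\to\int_Z\omega^r$. On the other hand, by the implicit function theorem a connected compact subset of $\{\zeta\}\times Z_\reg$ is a smooth limit of connected pieces of level sets of $\zeta_i\circ f$. Each such piece lies in one fiber, so $\int_Z\omega^r\leq V$. Hence $d_i=1$ for large $i$ and $\int_Z\omega^r=V$, and the assertions about fibers follow.

Along the limit flow $\lambda u_\lambda\to|\zeta|^2$ as $\lambda\to0$, because $u_Z$ is bounded. So at time $t_i$, by dominated convergence,
$$\frac{v-\psi}{\tau_i}=\int_0^1\lambda R\,d\lambda\to u-|\zeta|^2$$
locally uniformly on $M_\reg$. Together with Proposition \ref{peak}(i) this gives \eqref{quad}. For $A$ large $y_i\in D_i$, and then Proposition \ref{peak}(ii) gives $\zeta_i(y_i)\to0$.
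\end{proof}

To identify $Z$ we use the following facts from \cite{HL,BLXZ}. The invariant $h$ is defined for all $\mathbb{Q}$-Fano varieties, and is lower semicontinuous in $\mathbb{Q}$-Gorenstein families. It is attained by a unique special $\mathbb{R}$-test configuration, the {\em optimal degeneration}. The value of $\mathbf{H}^{\rm NA}$ on a special configuration depends only on the weights of the induced vector field on the anticanonical ring of the central fiber. For a Fano manifold $F$, the central fiber of the optimal degeneration has a unique equivariant weighted K-polystable degeneration, and this is $Z(F)$. On a variety with a soliton, the soliton vector field gives the optimal degeneration, and the entropy of the soliton is the right hand side of \eqref{mu}. The soliton is unique up to automorphisms \cite{BW}.

The varieties $Z$ in Proposition \ref{split} are weighted K-semistable for the weight $e^{-u_Z}\in[e^{-C},1]$. So their $\delta$-invariants are at least $e^{-C}$, and by \cite{Ji} they form a bounded family. Fix $k$ so that $|-kK|$ gives a projectively normal embedding of all of them and of all smooth fibers. Put
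$$E_y=H^0(X_y,-kK_X|_{X_y}),\qquad N+1=\dim E_y.$$
Let $\mathcal{H}$ be the locally closed subset of the Hilbert scheme of $\mathbb{P}^N$ consisting of the $\mathbb{Q}$-Fano varieties embedded by $|-kK|$, with the same Hilbert polynomial as the fibers.

\begin{lemma}\label{hilb}
In the setting of Proposition \ref{split}, approximate a basis of $H^0(Z,-kK_Z)$ by Proposition \ref{peak}(iii). For large $i$ the resulting sections restrict to a basis of $E_{y_i}$, and the corresponding embeddings of $X_{y_i}$ converge to $Z$ in $\mathcal{H}$.
\end{lemma}
\begin{proof}
By Lemma \ref{grad} the sum of the squared norms of these sections is bounded above and below on $X_{y_i}$, and the maps $\Phi_i$ that they define converge uniformly to the embedding of $Z$. The cycles $\Phi_{i*}[X_{y_i}]$ have the same degree as $Z$. So they converge to $Z$ with multiplicity one, and $\Phi_i$ is finite and birational onto its image.

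The birational images of Fano manifolds with the given Hilbert polynomial, under base-point-free subsystems of $|-kK|$, form a constructible subset of the Chow variety. Hence there is a flat family over a smooth curve whose general fiber is such an image, and whose central fiber is generically reduced with support $Z$. Since $Z$ is normal, Hironaka's lemma \cite[III.9.12]{Ha} shows that the central fiber is $Z$. The general fiber is then normal, and so is itself a Fano manifold of this type. Thus $Z$ has the Hilbert polynomial of $X_{y_i}$.

For each $d\geq1$, monomials of degree $d$ which form a basis of $H^0(Z,-dkK_Z)$ remain independent on $X_{y_i}$. By the vanishing of higher cohomology they form a basis there. The expansions of the other monomials in this basis converge, which is convergence in the Hilbert scheme.
\end{proof}

We equip $E_y$ with the Hermitian forms $H_{y,s}(\sigma)=\int_{X_y}|\sigma|_\Omega^2\,\Omega^r$. The next argument is that of \cite[Section 3]{CSW}, carried out with a parameter.

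\begin{proposition}\label{filt}
Let $\mathcal{C}\subset U$ be a compact connected set, at every point of which $\Theta$ is continuous. There are real numbers $a_0,\dots,a_N$, and flags $\mathcal{F}_y$ in $E_y$ weighted by these numbers and continuous in $y\in\mathcal{C}$, such that:
\begin{itemize}
\item[(i)] If $\sigma_\alpha$ is a continuous frame adapted to $\mathcal{F}_y$, then the Gram matrix of the sections $e^{a_\alpha s/2}\sigma_\alpha$ for $H_{y,s}$, and its inverse, are $e^{o(s)}$, locally uniformly in $y$.
\item[(ii)] $\mathcal{F}_y$ defines the optimal degeneration of $X_y$. Every limit with $y_i=y$ has $Z=Z(X_y)$, and $\Theta(y)=\mu(X_y)$.
\end{itemize}
\end{proposition}
\begin{proof}
Take a convergent blow-up sequence with $y_i\in\mathcal{C}$, and divide the sections of Lemma \ref{hilb} by $P_i(y_i)^{k+1}$. For fixed $\lambda$ their $\Omega$-norms are bounded on $X_{y_i}$ and converge on the regular part, and no volume is lost. So in this basis the forms $H_{y_i,s_i+s}$ converge to the corresponding forms of the self-similar flow on $Z$. These are $H_Z(e^{-s\Lambda}\cdot,\cdot)$, where $\Lambda$ is Hermitian and is induced, up to a fixed scalar, by the soliton vector field.

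There are only countably many possibilities for the spectrum of $\Lambda$. Indeed the soliton field is the minimizer of $\mathbf{H}^{\rm NA}$ on the Lie algebra of the torus which it generates, so it is determined by the weights of this torus. On the other hand the spectrum of $T_{y,s}=H_{y,s}^{-1}H_{y,s+1}$ is continuous in $(y,s)$, so its set of limit points as $s\to\infty$ is connected. Hence this spectrum converges, uniformly in $y\in\mathcal{C}$, to a fixed collection $\{e^{-a_\alpha}\}$. We also see that $T_{y,s+1}-T_{y,s}\to0$ uniformly, in the norm $H_{y,s}$.

Now let $s$ be an integer. Each gap among the $a_\alpha$ splits $E_y$ into a rapidly decaying and a slowly decaying spectral subspace of $T_{y,s}$. Passing from $s$ to $s+1$ multiplies the slope of a subspace over the slow one by a fixed factor less than $1$, up to an error which tends to zero. The same holds for the rapid subspace when passing from $s+1$ to $s$. It follows that the rapid subspaces converge uniformly as $s\to\infty$, and they define the continuous flag $\mathcal{F}_y$.

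Intersect this flag with the slow subspaces at a large time $s_*$. We get a splitting $E_y=\bigoplus E_{y,a}$, whose summands are close to the spectral subspaces of $T_{y,s}$ for all $s\geq s_*$. The error is uniformly small when $s_*$ is large, and it tends to zero as $s\to\infty$. So the summands are nearly orthogonal, and at each step $H_{y,s}$ is multiplied on $E_{y,a}$ by a factor close to $e^{-a}$. This proves (i), since a change of adapted frame stays bounded after conjugation by $\mathrm{diag}(e^{a_\alpha s/2})$.

Fix $y$, and embed $X_y$ using bases of the $E_{y,a}$. Let $\overline X$ be the flat limit of $X_y$ under $\mathrm{diag}(e^{a_\alpha s/2})$. Let $A_s$ be block diagonal matrices which make these bases $H_{y,s}$-orthonormal. By Lemma \ref{hilb}, along a blow-up sequence we may assume that $A_{s_i}X_y\to Z$, with $\mathrm{diag}(a_\alpha)$ inducing the soliton field of $Z$. Now $A_s$ is $\mathrm{diag}(e^{a_\alpha s/2})$ times a commuting matrix which, with its inverse, is $e^{o(s)}$. So the component of top weight of the Hilbert point of $X_y$, which represents $\overline X$, dominates under $A_s$. Therefore $A_{s_i}\overline X\to Z$ as well.

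It follows that $\overline X\in\mathcal{H}$, and that the special configuration defined by $\mathcal{F}_y$ has $\mathbf{H}^{\rm NA}=h(Z)$. By semicontinuity $h(Z)\leq h(X_y)$, so this configuration is the optimal one and $h(Z)=h(X_y)$. Since $\Theta(y)$ is the entropy of $Z$, we get $\Theta(y)=\mu(X_y)$. Finally, as in \cite{CSW}, the automorphism group of $Z$ together with its vector field is reductive, so Luna's slice theorem gives an equivariant test configuration from $\overline X$ to $Z$. Hence $Z=Z(X_y)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{dens} and of Theorem \ref{main}(b)]
By Baire's theorem the lower semicontinuous function $\Theta$ is continuous at a dense set of points of $Y\backslash S$. At these points $\Theta(y)=\mu(X_y)\leq\mu_{\rm gen}$, by Proposition \ref{filt} with $\mathcal{C}=\{y\}$. By lower semicontinuity $\Theta\leq\mu_{\rm gen}$ on all of $Y\backslash S$. With Theorem \ref{lower}, this proves Theorem \ref{dens}.

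In particular $\Theta$ is constant on the open set $Y^\circ$. So Propositions \ref{split} and \ref{filt} apply at every point of $Y^\circ$, and give Theorem \ref{main}(b).
\end{proof}

\section{Almost holomorphic lifts}\label{sectlift}
From now on $U$ is a small coordinate ball whose closure lies in a chart of $Y^\circ$, and all estimates are uniform over compact subsets of $U$. We write $A\lesssim B$ if $A\leq C_\ve\tau^{-\ve}B$ for every $\ve>0$. The letter $\kappa$ denotes a large exponent, which may increase from line to line.

Let $\rr\leq1$ be the parabolic curvature radius of the flow, measured with $\Omega$. It satisfies
\begin{equation}\label{rm}
|\nabla\rr|_\Omega+|\de_s\rr^2|\leq C,\qquad\nu_y(\rr\leq\rho)\leq C\rho^3.
\end{equation}
For the first bound see \cite[Section 6]{Ba3}. For the second, $\rr$ is comparable to the curvature radius of the time slice, by forward and backward pseudolocality \cite{BZ}. So $\rr^{-7/2}$ has bounded integral on unit balls by \cite[Theorem 1.7]{Ba1}. One then sums over unit balls, using the Gaussian upper bound for $\nu_y$ \cite[Theorem 7.2]{Ba2} and the exponential bound for the volume of balls \cite{BZ}.

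\begin{lemma}\label{holo}
The flags $\mathcal{F}_y$ depend holomorphically on $y\in U$. Let $\sigma_\alpha$ be a holomorphic adapted frame, and consider the embeddings
$$\Phi_s=\big(z,[\hat\sigma_0:\dots:\hat\sigma_N]\big):X_U\to U\times\mathbb{P}^N,\qquad\hat\sigma_\alpha=e^{a_\alpha s/2}\sigma_\alpha.$$
Then the induced holomorphic maps $U\to\mathcal{H}$ converge locally uniformly, as $s\to\infty$, to a map into $\mathcal{H}$.
\end{lemma}
\begin{proof}
Realize the Hilbert scheme using equations of a fixed large degree $d$. The top weight of the Hilbert point of $X_y$ with respect to $\mathcal{F}_y$ is the weight of the Hilbert point of $Z(X_y)$. It is determined by the spectra of $\Lambda$ in degrees $k$ and $dk$. By the proof of Proposition \ref{filt} these do not depend on $y$. Call this weight $w_0$.

In the flag bundle over $U$, the pairs $(y,\mathcal{F})$ for which the top weight is at most $w_0$ form an analytic set, which contains the graph of $y\mapsto\mathcal{F}_y$. Let $(y',\mathcal{F}')$ be a point of this set near $(y,\mathcal{F}_y)$. Its flat limit is close to that of $(y,\mathcal{F}_y)$ and is invariant under the same torus. So it lies in $\mathcal{H}$, and $\mathcal{F}'$ is special with $\mathbf{H}^{\rm NA}=h(X_y)=h(X_{y'})$. By uniqueness $\mathcal{F}'=\mathcal{F}_{y'}$. The continuous section $\mathcal{F}_y$ thus has analytic graph, and is holomorphic. The last statement holds because the top weight is constant.
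\end{proof}

We compare $\Omega$ with the metric $\hat\Omega=\Phi_s^*(\tau^{-1}\ddbar|z|^2+\omega_{FS})$. The limits may be singular, so the comparison has to degenerate, and we need it to do so only polynomially in the curvature radius.

\begin{proposition}\label{comp}
We have $\hat\Omega\lesssim\Omega\lesssim\rr^{-\kappa}\,\hat\Omega$.
\end{proposition}
\begin{proof}
Fix $y$ and $t$, and measure distances with $\Omega$. Every sequence in $Y^\circ$ is admissible, so Propositions \ref{peak} and \ref{split} provide, with uniform constants, a function $P$ on $U$ and a chart $\zeta:D\to\{|\zeta|<2\}$ with $\zeta(y)$ small. The function $Q=|P|^2e^{-v/\tau}$ is bounded, and is bounded below on $X_D$. By the proof of Lemma \ref{hilb}, the sum of the squared $\Omega$-norms of an $H_{y,s}$-orthonormal basis is bounded above and below on $X_y$. So Proposition \ref{filt}(i) gives
\begin{equation}\label{c0}
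1\lesssim\sum|\hat\sigma_\alpha|^2_\Omega\lesssim1.
\end{equation}
Applying Lemma \ref{grad} to $P^{k+1}\hat\sigma_\alpha$, we get $\Phi_s^*\omega_{FS}\lesssim\Omega$ along $X_y$. With \eqref{basic} this is the first inequality. The second takes four steps.

{\em Step 1: the chart.} Let $\mathsf{G}(y,s)$ be the average over $X_y$ of the matrix $\langle dz_p,dz_q\rangle_{\omega(t)}$. In a blow-up, the matrix $\langle d\zeta_i^p,d\zeta_i^q\rangle$ is bounded on the fiber and converges to the identity on the regular part, for each $\lambda\in(0,1]$. Hence
$$\mathsf{G}(y,s+1)=(1+o(1))\mathsf{G}(y,s),\qquad\tau\mathsf{G}(y,s)=(1+o(1))\frac{\de z}{\de\zeta}\Big(\frac{\de z}{\de\zeta}\Big)^*$$
as Hermitian forms. The first relation gives $\mathsf{G}^{-1}\lesssim1$, and then the second gives
\begin{equation}\label{chart}
\ddbar|\zeta|^2\lesssim\tau^{-1}\ddbar|z|^2\quad\text{at }y.
\end{equation}

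{\em Step 2: peak sections at all scales.} On $X_D$ the metric $|\varsigma|_*^2=|\varsigma|^2_\Omega Q^l$ on $-lK_X$ has curvature $l\Omega$. We claim that there is an integer $l_0$ with the following property. For every $l\geq1$ and every $x'$ within distance $1$ of $X_y$, there is $\varsigma\in H^0(X_D,-l_0lK_X)$ such that
\begin{equation}\label{ds}
|\varsigma|_*(x')=1,\quad|\varsigma|_*+l^{-1/2}\big|\nabla|\varsigma|_*\big|\leq C,\quad|\varsigma|_*\leq\tfrac12\ \text{ outside }B(x',l^{-1/2}).
\end{equation}
This is the construction of Donaldson-Sun \cite[Section 3]{DS}, adapted to the flow in \cite[Section 8]{JST}, and we check its hypotheses. The property is preserved by taking powers, so it is enough to establish it along a subsequence of any sequence of data $(y,t,x',l)$.

The flows rescaled to $l\Omega$ have bounded scalar curvature and entropy. By \cite{Ba1,Ba3}, the spaces $(X,l\Omega,x')$ subconverge to a space whose tangent cones are Ricci-flat K\"ahler cones with singular set of codimension at least $4$, and all convergence is smooth on regular parts. As in \cite{DS}, for a suitable large $l_0$ the Gaussian section on such a cone can be cut off and transplanted to a section of $-l_0lK_X$, supported in $B(x',l^{-1/2})$, whose $\db$ is as small as we like in $L^2$. Multiply it by $P^{l_0l+1}$ and correct it by H\"ormander's estimate on $X_U$. Lemma \ref{grad} is uniform in the power of the bundle, and it turns the small $L^2$ error into a small uniform error. Dividing by $P^{l_0l+1}$ and normalizing gives \eqref{ds}.

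{\em Step 3: extending a jet.} Let $x\in X_y$ and $\rho\leq\rho_0$, where $\rho_0$ is small and fixed. We claim that if $g$ is holomorphic on $B(x,\rho)$ and $|g|\leq1$, then there is a holomorphic function on $B(x,2\rho)$ with the same $1$-jet at $x$, which is bounded by a uniform constant.

Let $\mathcal{A}=\{\rho/4\leq d(x,\cdot)\leq\rho/2\}$ and $l=\lceil25\rho^{-2}\rceil$. For $x'\in\mathcal{A}$, subtract from the section \eqref{ds} at $x'$ the multiple of the section at $x$ which makes it vanish at $x$. The result has norm at least $3/4$ at $x'$. Let $w$ be the maximum of $(n+1)\log|\cdot|_*^2$ over finitely many of these sections, chosen so that $w\geq-C$ on $\mathcal{A}$. Then $w\leq C$ and $\ddbar w\geq-C\rho^{-2}\Omega$ on $X_D$. A holomorphic function which is locally in $L^2(e^{-w})$ vanishes to second order at $x$.

Next use \eqref{ds} at $x$, with $l$ a small multiple of $\rho^{-2}$. The set $\mathcal{U}=\{|\varsigma|_*>1/2\}$ is then pseudoconvex and contains $B(x,4\rho)$. On it $w'=-\log|\varsigma|^2_*$ is bounded, and $\ddbar w'\geq C^{-1}\rho^{-2}\Omega$. Let $\chi$ be a cutoff which equals $1$ near $x$ and has gradient $O(1/\rho)$, supported in $\mathcal{A}$. For $C'$ large, the volume form $e^{-w-C'w'}Q\,dV$ has curvature at least $\rho^{-2}\Omega$. So we can solve $\db g'=g\,\db\chi$ on $\mathcal{U}$ with $\int|g'|^2e^{-w}dV\leq C\rho^{2n}$. By the mean value inequality, $\chi g-g'$ proves the claim.

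{\em Step 4: conclusion.} Let $\rho$ be a small fixed multiple of $\rr(x)$. Every unit covector at $x$ is the differential of a bounded holomorphic function on $B(x,\rho)$. Applying Step 3 about $\log_2(\rho_0/\rho)$ times, we may take this function $g$ to be defined on $B(x,\rho_0)$, with $|g|\leq\rho^{-\kappa}$.

Say that $\hat\sigma_0$ is the largest of the $\hat\sigma_\alpha$ at $x$. For a fixed large $d$, correct $\chi g\hat\sigma_0^d$ on $X_D$ using the weight $w$ at scale $\rho_0$. We obtain a holomorphic section $\varsigma$ of $-dkK_X$, with $|\varsigma|_\Omega\lesssim\rho^{-\kappa}$ over $\{|\zeta|\leq1\}$, such that $\varsigma/\hat\sigma_0^d$ has the $1$-jet of $g$ at $x$.

By Lemma \ref{holo} the embedded fibers over $D$ lie in a small subset of a fixed compact part of $\mathcal{H}$. So one set of monomials $\hat\sigma^I$ of degree $d$ restricts to a basis on all of them, with uniform bounds. By \eqref{c0} we get $\varsigma=\sum c_I(\zeta)\hat\sigma^I$, with $c_I$ holomorphic and $|c_I|\lesssim\rho^{-\kappa}$ for $|\zeta|\leq1$. The Cauchy estimates and \eqref{chart} now give $|dg|_{\hat\Omega}(x)\lesssim\rho^{-\kappa}$. As $dg(x)$ was any unit covector for $\Omega$, we are done.
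\end{proof}

\begin{proposition}\label{lift}
There are smooth time-dependent $(1,0)$ vector fields $V_1,\dots,V_m$ on $X_U$ with $dz_q(V_p)=\delta_{pq}$ such that, with norms and derivatives taken with respect to $\omega(t)$,
$$|V_p|+|\db V_p|+\sqrt\tau\,\big|\de_tV_p-g^{j\bar l}\nabla_j\nabla_{\bar l}V_p\big|\lesssim\rr^{-\kappa}.$$
\end{proposition}
\begin{proof}
On a member of $\mathcal{H}$, the Fubini-Study metric on $\mathcal{O}(1)\cong-kK$ defines a volume form up to a constant. Let $\mathsf{J}$ be the ratio of $\omega_{FS}^r$ to this volume form, normalized to have maximum $1$. Up to normalization, $\mathsf{J}^k$ is the squared norm of the natural map from the $k$th tensor power of the sheaf of K\"ahler $r$-forms to $\mathcal{O}(kK)$. The universal family is $\mathbb{Q}$-Gorenstein over a resolution of $\mathcal{H}$, so $\mathsf{J}$ is a continuous semialgebraic function on it. Where $\mathsf{J}\neq0$ the sheaf of $r$-forms modulo torsion is invertible, so the Nash blow-up is trivial, and the fiber is smooth there by \cite{No}.

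Let $\mathsf{D}$ be the norm of the $(N-r)$-minors of the Jacobian matrix of an orthonormal basis of equations. It vanishes exactly at the singular points of fibers. By the \L ojasiewicz inequality, $\mathsf{J}^\kappa\leq C\mathsf{D}$ over compact subsets of $\mathcal{H}$. By \eqref{c0}, on each fiber $\mathsf{J}\circ\Phi_s$ is a constant multiple of $\hat\Omega^n/\Omega^n$, up to factors which are $\lesssim1$ together with their inverses. So Proposition \ref{comp} gives
\begin{equation}\label{jac}
(\mathsf{D}\circ\Phi_s)^{-1}\lesssim\rr^{-\kappa}.
\end{equation}

Define $V_p$ by $\Phi_{s*}V_p=\de/\de z_p+\mathbf{n}_p$, where $\mathbf{n}_p$ is tangent to $\mathbb{P}^N$ and orthogonal to the embedded fiber. By Lemma \ref{holo}, $\Phi_s(X_U)$ is cut out locally in $z$ by equations $\mathsf{P}(z,\cdot)$ whose coefficients are holomorphic in $z$ and bounded uniformly in $s$. The vector $\mathbf{n}_p$ is the solution of least norm of the linear system $d\mathsf{P}(\mathbf{n}_p)=-\de\mathsf{P}/\de z_p$. So $\mathbf{n}_p$ and its first two derivatives are bounded by $C\mathsf{D}^{-\kappa}$, in the product metric of $U\times\mathbb{P}^N$.

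The matrices $\mathrm{diag}(e^{a_\alpha s/2})$ preserve $\de/\de z_p$. Hence $V_p$ depends on $s$ only through the Fubini-Study metric used to define orthogonality, and $\de_sV_p$ is vertical with Fubini-Study norm at most $C\mathsf{D}^{-\kappa}$. We also have $\db V_p=\db\mathbf{n}_p$. In holomorphic coordinates at scale $\rr$, Proposition \ref{comp} and the Cauchy estimates bound the derivatives of $(z/\sqrt\tau,[\hat\sigma])$, and the inverse of its differential, by $\lesssim\rr^{-\kappa}$. With \eqref{jac} this gives
$$\sqrt\tau|V_p|_\Omega+|\db V_p|_\Omega+|\nabla\db V_p|_\Omega+|\de_sV_p|_\Omega\lesssim\rr^{-\kappa},$$
which is the stated estimate after scaling back to $\omega(t)$.
\end{proof}

\section{The limiting metric}\label{sectmet}
It remains to prove Theorem \ref{main}(a). All norms are now taken with respect to $\omega(t)$. The lengths of $dz_p$ and of $V_p$ are both nearly subsolutions of the heat equation, while $dz_p(V_p)=1$. For bundles, the second fact is what bounds the metric on the base in \cite{FZ,JS3}. We play the two against each other, in the spirit of the Evans-Krylov estimate, to get a rate of convergence.

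Fix a ball $U'\Subset U$, and a cutoff $\chi$ on $U$ which equals $1$ near $\overline{U'}$. For $y\in U'$ consider the Hermitian matrix
$$G(y,t)_{pq}=\int\chi^2\langle dz_p,dz_q\rangle\,d\nu_y,$$
which is bounded by \eqref{basic}.

\begin{proposition}\label{decay}
There are $\alpha,C>0$ and matrices $G_T(y)\geq C^{-1}$ such that $|G(y,t)-G_T(y)|\leq C\tau^\alpha$ for all $y\in U'$.
\end{proposition}
\begin{proof}
{\em Step 1: two monotone quantities.} Since $\Box\langle dz_p,dz_q\rangle=-\langle\nabla dz_p,\nabla dz_q\rangle$, we have
\begin{equation}\label{Gmon}
-2\mathsf{H}-C\tau\leq\de_sG\leq-\tfrac12\mathsf{H}+C\tau,\qquad\mathsf{H}_{pq}=\tau\int\chi^2\langle\nabla dz_p,\nabla dz_q\rangle\,d\nu_y.
\end{equation}
Let $\kappa\geq 1$ exceed the exponent in Proposition \ref{lift}, and put
$$\rho=\tau^{1/(4\kappa+2)},\qquad\gamma=\frac1{8\kappa},\qquad\delta=\rho^{1/4}.$$
Where $\rr\geq\rho$, the three terms in Proposition \ref{lift} are at most $\rho^{-\kappa}$. Let $\eta$ be the product of $\chi$ and a cutoff in $\rr/\rho$ which vanishes for $\rr\leq\rho$ and equals $1$ for $\rr\geq2\rho$. By \eqref{rm}, \eqref{basic} and \eqref{heat},
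$$\tau(|\nabla\eta|^2+|\de_t\eta|)\leq C\rho^{-2},\qquad\nu_y(\eta\neq1)\leq C\rho^3.$$

Write $V=V_p$ and $\mathsf{E}=\de_tV-g^{j\bar l}\nabla_j\nabla_{\bar l}V$. Then
$$\Box|V|^2=-|\nabla^{1,0}V|^2-|\db V|^2+2\mathrm{Re}\langle\mathsf{E},V\rangle.$$
Since $|V|\geq|dz_p|^{-1}\geq C^{-1}$, it follows that
$$\Box|V|^{2\gamma}\leq-\tfrac{\gamma^2}2|V|^{2\gamma-2}|\nabla^{1,0}V|^2+C(|\db V|^2+|\mathsf{E}|).$$
Put $W_p=\eta|V_p|^{\gamma-1}V_p$ and $A_p=\int|W_p|^2d\nu_y$. We integrate this inequality against $\eta^2d\nu_y$, and integrate the term containing $\Delta\eta^2$ by parts. After multiplying by $\tau$, the errors are bounded by
$$C\sqrt\tau\rho^{-2\kappa}+C\rho^{-2\gamma\kappa}\,\tau\int\big(|\nabla\eta|^2+|\de_t\eta|+|\nabla\eta||\nabla b|\big)d\nu_y\leq C\rho+C\rho^{-1/4}\rho^{1/2},$$
where we used \eqref{heat}. Hence
\begin{equation}\label{Amon}
\de_sA_p\leq-C^{-1}\tau\int|\nabla W_p|^2d\nu_y+C\delta,
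\end{equation}
where $\nabla$ is the full covariant derivative. In particular $A_p\leq C$.

Let $\ell_p=z_p+\sum_{q\neq p}c_qz_q$ minimize $B_p=\int\chi^2|d\ell_p|^2d\nu_y$, so that $1/B_p=(G^{-1})_{pp}$. Since $d\ell_p(V_p)=1$, Jensen's inequality on $\{\eta=1\}$ gives
\begin{equation}\label{jen}
A_p\geq(1-C\rho^3)B_p^{-\gamma}.
\end{equation}
So $B_p\geq C^{-1}$, and therefore $G\geq C^{-1}$.

In any blow-up, the Lipschitz holomorphic functions $(z-y_i)/\sqrt{\tau_i}$ subconverge to Lipschitz holomorphic functions on $\C^m\times Z$ which vanish at $\zeta=0$. These are linear, so
\begin{equation}\label{lin}
(z-y_i)/\sqrt{\tau_i}\to\mathsf{A}\zeta,\qquad\mathsf{A}\mathsf{A}^*=\lim G(y_i,t_i)\geq C^{-1}.
\end{equation}

{\em Step 2: a spectral gap.} We claim that for $t$ close to $T$, every Lipschitz $(1,0)$ vector field $W$ with $\int\chi\,dz_q(W)\,d\nu_y=0$ for all $q$ satisfies
\begin{equation}\label{gap}
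\int|W|^2d\nu_y\leq C\tau\int|\nabla W|^2d\nu_y.
\end{equation}
If not, we get a blow-up sequence and fields $W_i$ of unit $L^2$ norm in the rescaled metrics, with $\nabla W_i\to0$ in $L^2$. By the Poincar\'e inequality in \eqref{heat}, $|W_i|\to1$ in $L^2$. So a subsequence converges on $M_\reg$ to a parallel unit vector field. By the construction of the splitting, this field is tangent to $\C^m$. By \eqref{lin} and the hypothesis it is annihilated by $d\zeta$, which is absurd.

{\em Step 3: decay.} Let
$$\mathcal{E}=\sum_p(A_p-B_p^{-\gamma}),\qquad\mathcal{D}=\tr\,\mathsf{H}+\tau\sum_p\int|\nabla W_p|^2d\nu_y.$$
From \eqref{Gmon}, \eqref{Amon} and \eqref{jen},
\begin{equation}\label{E1}
\mathcal{E}\geq-C\delta,\qquad\de_s\mathcal{E}\leq-C^{-1}\mathcal{D}+C\delta.
\end{equation}
We claim that also
\begin{equation}\label{E2}
\mathcal{E}\leq C(\mathcal{D}+\delta).
\end{equation}
Fix $p$ and drop it from the notation. Let $\ell^\sharp$ be the $(1,0)$ field dual to $d\ell$. By minimality, $\int\chi^2dz_q(\ell^\sharp)d\nu_y$ vanishes for $q\neq p$ and equals $B$ for $q=p$. So for a suitable bounded constant $c$, the field $W'=W-c\chi\ell^\sharp$ satisfies the hypothesis of \eqref{gap}. This gives $\int|W'|^2d\nu_y\leq C(\mathcal{D}+\delta)$.

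Let $\vartheta$ be the angle between the complex lines of $V$ and $\ell^\sharp$, so that $|V||d\ell|\cos\vartheta=1$. Where $\eta=1$, using $|d\ell|\leq C\leq C'|V|$, we have
$$(|V||d\ell|)^\gamma-1\leq(|V||d\ell|)^\gamma\sin^2\vartheta\leq C|V|^{2\gamma}\sin^2\vartheta\leq C|W'|^2.$$
The functions $g_1=|W|$ and $g_2=(\chi^2|d\ell|^2)^{\gamma/2}$ therefore satisfy $\int g_1g_2\,d\nu_y\leq1+C(\mathcal{D}+\delta)$.

By the Poincar\'e inequality, $g_1$ and $\chi^2|d\ell|^2$ have variance at most $C(\mathcal{D}+\delta)$. The second function is bounded, and its mean is $B\geq C^{-1}$. Taylor's formula about $B$ then shows that $\Var(g_2)\leq C(\mathcal{D}+\delta)$ and $\int g_2\,d\nu_y\geq B^{\gamma/2}-C(\mathcal{D}+\delta)$. Bounding the covariance of $g_1$ and $g_2$ by their variances, we obtain
$$\int g_1\,d\nu_y\leq B^{-\gamma/2}+C(\mathcal{D}+\delta).$$
Since $A=(\int g_1d\nu_y)^2+\Var(g_1)$ is bounded, \eqref{E2} follows.

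Now $\delta$ is a positive power of $\tau=e^{-s}$. So \eqref{E1} and \eqref{E2} give $\mathcal{E}\leq C\tau^\alpha$ for some $\alpha>0$, and then $\int_s^\infty\mathcal{D}\leq C\tau^\alpha$. The proposition follows by integrating \eqref{Gmon}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(a)]
By \eqref{lin} and Proposition \ref{split}, fibers over points of $U'$ with $|y-y'|\leq\sqrt\tau$ are within distance $C\sqrt\tau$ at time $t$. Subdividing a segment, we see that for all $x\in X_y$ and $x'\in X_{y'}$ over $U'$,
\begin{equation}\label{dist}
d_{\omega(t)}(x,x')\leq C(|y-y'|+\sqrt\tau).
\end{equation}
Let $g$ solve the heat equation starting at time $t$ from $\chi^2\langle dz_p,dz_q\rangle$. It is bounded, so the standard gradient estimate along the Ricci flow gives $|\nabla g|\leq C/\sqrt\tau$ at all times $t'\geq T-\tau/2$. Its integral against $\nu_y$ at time $t'$ is $G(y,t)_{pq}$. Using \eqref{heat} and \eqref{dist} at time $t'$, and letting $t'\to T$, we get
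$$|G(y,t)-G(y',t)|\leq C|y-y'|/\sqrt\tau.$$
Taking $\tau=|y-y'|$ and applying Proposition \ref{decay}, we conclude that $G_T$ is H\"older continuous on $U'$.

Let $\omega'$ be the Hermitian metric on $U'$ for which $\langle dz_p,dz_q\rangle=(G_T)_{pq}$. It remains to see that $\omega_T=\omega'$. Given $(y_i,t_i)\to(y,T)$, \eqref{quad} and \eqref{lin} show that along a subsequence the functions
$$\xi\mapsto\tau_i^{-1}\psi(y_i+\sqrt{\tau_i}\,\xi)$$
converge locally uniformly to $|\mathsf{A}^{-1}\xi|^2$ after subtracting pluriharmonic functions, where $\mathsf{A}\mathsf{A}^*=G_T(y)$. So the mollification of $\omega_T=\ddbar\psi$ at scale $\sqrt{\tau_i}$, evaluated at $y_i$, converges to $\omega'(y)$. As the sequence was arbitrary, the mollifications of $\omega_T$ converge to $\omega'$ locally uniformly. They also converge weakly to $\omega_T$, and the theorem is proved.
\end{proof}

We end with two remarks on the scope of these arguments.

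\begin{remark}
The lower bound in Theorem \ref{lower} is what makes the good set Zariski open. Without it, Section \ref{sectfib} would identify the blow-up limits only at the points of continuity of $\Theta$, which a priori form just a residual set depending on $\omega_0$.
\end{remark}

\begin{remark}
The H\"older exponent that we obtain is not explicit. It depends on the spectral gap \eqref{gap}, and on the exponent $\kappa$, which reflects the singularities of the varieties $Z(X_y)$. To get higher regularity of $\omega_T$ by this method, one would need lifts $V_p$ whose $\db$ is controlled by arbitrarily small negative powers of the curvature radius.
\end{remark}

\end{document}
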